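\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\OO}{\mathcal O}\newcommand{\HH}{\mathcal H}\newcommand{\MM}{\mathcal M}
\newcommand{\TT}{\mathcal T}\newcommand{\NN}{\mathcal N}\newcommand{\cS}{\mathcal S}
\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}\newcommand{\DD}{\mathbb D}
\newcommand{\vir}{\mathrm{vir}}\newcommand{\NL}{\mathrm{NL}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\RHom}{RHom}
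\DeclareMathOperator{\Hilb}{Hilb}\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\fib}{fib}

\title[Surface sheaves on Fano threefolds]{Surface sheaves on Fano threefolds.\\ Twisting and modularity in every divisor class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the modularity predicted by S-duality for Donaldson--Thomas invariants of two-dimensional sheaves on $\PP^3$, on the quadric, and on every Fano threefold for which $-K-2H$ is nef for some ample globally generated $H$. The supports move in an arbitrary ample base point free linear system. They may be non-normal, reducible or non-reduced, and the sheaves may have any rank on their components. For each Chern character without strictly semistable sheaves, the invariant is a Fourier coefficient of the Noether--Lefschetz series of the linear system divided by a power of $\eta$. We prove that this series is a holomorphic vector-valued modular form. For surfaces in $\PP^3$ this extends the theorem of Maulik and Pandharipande from degree four to every degree.
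\end{abstract}
\maketitle

\section{Introduction}

Let $Y$ be a smooth projective threefold and let $L$ be an ample line bundle. S-duality predicts that the virtual counts of pure sheaves supported on members of $|L|$ are Fourier coefficients of a modular form \cite{MSW,GSY,GS1}. The smooth members suggest which form it should be. A rank-one sheaf on a smooth surface is a line bundle tensored with an ideal of points. The ideals produce a power of Dedekind's function $\eta$. The line bundles exist along Noether--Lefschetz loci, whose degrees in a compact family of smooth surfaces are modular by Kudla and Millson \cite{KM}. The difficulty lies in the singular members.

The known cases are those in which these members can be avoided or have very simple singularities. Gholampour and Sheshmani prove modularity when $-K_Y$ is so positive relative to $L$ that the surfaces have no holomorphic two-forms \cite{GS2}. On $\PP^3$ the latter condition means degree at most three. They also treat fibers of K3 fibrations with nodes \cite{GS1}, using the work of Maulik and Pandharipande \cite{MP}. Sheshmani has recently proved the prediction for the hyperplane class of the quintic \cite{S1,S2,S3}. There all members have rational double points, and the Behrend function is analyzed for each type of singularity.

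We ask what happens in a class of arbitrary multiplicity.

\textbf{Two obstacles.} A member of $|L|$ can now have curves of singularities and multiple components, and a stable sheaf can have high rank on a component. No case-by-case analysis is possible. The second obstacle concerns periods. The monodromy around such members is in general infinite, so the period map does not extend to a compact base. Feyzbakhsh and Thomas proposed a proof of modularity by the theta forms of Garcia \cite{Ga}, and pointed out this failure of compactness \cite{FT}.

\textbf{The method.} One inequality removes both obstacles when $-K_Y$ is positive enough. After the natural point insertions, each stratum of singular surfaces has dimension smaller than the geometric genus of their resolutions. We twist the sheaves by a small, generic, smoothly varying class in $H^2(T,\OO_T)$. The inequality shows that no twisted sheaf survives on a singular surface. It also allows us to deform the period map near the discriminant so that the Kudla--Millson form vanishes there identically, without changing the count.

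\subsection{Which numbers are being computed?}
We work over $\CC$, write $A=-K_Y$, and assume throughout that
\begin{equation}\label{eq:hyp}
 A-2H\ \text{is nef for some ample globally generated line bundle }H.
\end{equation}
Then $Y$ is Fano. Examples are $\PP^3$, the quadric, the cubic, all other del Pezzo threefolds of degree at least two, and $\PP^1\times\PP^2$. Let $L$ be ample and globally generated, and let $i:T\hookrightarrow Y$ be a smooth member of $|L|$. Put
\[
 p=h^{2,0}(T),\qquad e=1+\tfrac12A\cdot L^2,\qquad \delta=L^3+c_2(Y)\cdot L .
\]
Riemann--Roch gives $\dim|L|=p+e$.

Fix a polarization and a Chern character $v=(0,L,\beta,\kappa)$ for which every Gieseker semistable sheaf is stable. The moduli space $M(v)$ is projective and has a virtual class of dimension $e$. The support cycle, counted with multiplicities, gives a morphism $\dv:M(v)\to|L|$. With $h$ the hyperplane class of $|L|$, the invariant is
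\[
 \Omega(v)=\int_{[M(v)]^{\vir}}\dv^*h^{e}.
\]
It counts stable sheaves whose support passes through $e$ general points.

Let $\Gamma$ be the orthogonal complement of $H^2(Y,\ZZ)$ in the unimodular lattice $H^2(T,\ZZ)$. It is even, since $K_T$ comes from $Y$, and its positive index is $2p$. Monodromy acts trivially on $\Gamma^*/\Gamma$. By the Lefschetz theorem there is $\gamma\in H^2(T,\ZZ)$ with $i_*\gamma=\beta+L^2/2$. Its projection $\gamma_0\in\Gamma^*$ has a well-defined class $\mu(v)\in\Gamma^*/\Gamma$. Put
\[
 \Delta(v)=\tfrac12\beta^2+\tfrac1{24}L^3-\kappa,
\]
where $\beta^2$ is computed with the form dual to $L\cdot x\cdot y$ on $H^2(Y,\QQ)$. If $v=\ch i_*(\ell\otimes I_Z)$, with $c_1(\ell)=\gamma$ and $Z$ of length $n$, then Grothendieck--Riemann--Roch gives
\begin{equation}\label{eq:Delta}
 \Delta(v)=n-\tfrac12\gamma_0^2 .
\end{equation}

\subsection{The Noether--Lefschetz series}
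Let $B\subset|L|$ be a general linear subspace of dimension $p$, and let $\pi:\TT\to B$ be the family of surfaces. Write $D\subset B$ for the discriminant and $B^\circ=B\setminus D$. All members satisfy $H^1(T,\OO_T)=0$, and
\begin{equation}\label{eq:H}
 \HH=R^2\pi_*\OO_\TT\simeq H^0(Y,K_Y+L)^*\otimes\OO_B(-1)
\end{equation}
is a vector bundle of rank $p$. A class $\gamma$ on a smooth member is algebraic when $\gamma^{0,2}\in\HH$ vanishes. We perturb this equation by a generic $C^\infty$ section $\sigma$ of $\HH$ over $B$, and define
\[
 \NL_{\mu,m}=\#\{(b,\gamma):\ b\in B^\circ,\ \gamma\in\mu+\Gamma,\ \gamma^2=-2m,\ \gamma^{0,2}=\sigma(b)\},
\]
counted with signs. This is an algebraic invariant. It is the intersection number of the zero section with the closure of the graphs of $\gamma^{0,2}$, so it includes classes that become algebraic only in a singular limit (Section~\ref{sec:limits}). Put $q=e^{2\pi i\tau}$ and $\NN_\mu=\sum_m\NL_{\mu,m}q^m$.

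\begin{theorem}[Modularity of the periods]\label{thm:NL}
The numbers $\NL_{\mu,m}$ are finite and independent of the generic section $\sigma$. The vector $(\NN_\mu)$ is a holomorphic modular form of weight $k=\frac12\rk\Gamma$ for the Weil representation of $\Gamma(-1)$. In particular
\[
 \NN_\mu(-1/\tau)=(-1)^p\frac{(\tau/i)^k}{\sqrt{|\Gamma^*/\Gamma|}}\sum_\nu e^{2\pi i\,\mu\cdot\nu}\NN_\nu(\tau).
\]
\end{theorem}

\begin{theorem}[S-duality in every divisor class]\label{thm:main}
Assume \eqref{eq:hyp}. For every ample globally generated $L$, every polarization and every $v=(0,L,\beta,\kappa)$ without strictly semistable sheaves,
\[
 \Omega(v)=\bigl[q^{\Delta(v)-\delta/24}\bigr]\ \frac{\NN_{\mu(v)}(\tau)}{\eta(\tau)^{\delta}} .
\]
Thus these invariants do not depend on the polarization. They are Fourier coefficients of one weakly holomorphic vector-valued modular form, of weight $-e-\frac12b_2(Y)$.
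\end{theorem}

For surfaces of degree $d$ in $\PP^3$ one has
\[
 p=\binom{d-1}{3},\qquad \delta=d^3+6d,\qquad k=\tfrac12(d^3-4d^2+6d-3),
\]
and the final weight is $-2d^2-\frac32$. The case $d=4$ of Theorem~\ref{thm:NL} is due to Maulik and Pandharipande \cite{MP}. If $d$ is coprime to $\deg\beta+d/2$, the stability assumption holds for all $\kappa$, and Theorem~\ref{thm:main} gives the whole generating series. Since the weight is negative, finitely many coefficients determine all the others. Corollary~\ref{cor:growth} gives the growth rate $\log\Omega(v)\sim2\pi\sqrt{\delta\Delta(v)/6}$, with the same central charge as in \cite{MSW}.

\subsection{Scope and plan of the paper}
We do not prove the conjecture for Calabi--Yau threefolds in higher multiplicity. There our inequality becomes an equality on the strata $T_1+T_2$ and $2T_1$, and mock modular forms are expected \cite{ABMP}. Fano threefolds not satisfying \eqref{eq:hyp}, such as the quartic used in \cite{S1}, are not covered. Neither are the generalized invariants of classes with strictly semistable sheaves.

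Section~\ref{sec:strata} proves the inequality. It is an analogue of the Severi inequality for curves, which plays a similar role in Ng\^o's support theorem \cite{Ngo}. Section~\ref{sec:hodge} extends the Hodge norm to all singular members. Section~\ref{sec:theta} proves Theorem~\ref{thm:NL}, using Branchereau's description of the Kudla--Millson form \cite{Br}. Section~\ref{sec:twist} constructs the twisted virtual class. Perturbing in the direction of $H^2(\OO)$ goes back to the twistor families of Bryan and Leung \cite{BL}, and Hotchkiss and Perry vary Brauer classes in Donaldson--Thomas theory \cite{HP}. The power of $\eta$ comes from Carlsson and Okounkov \cite{CO}, as in \cite{GS2}. Section~\ref{sec:limits} completes the proof of Theorem~\ref{thm:main}, using Schnell's extended locus of Hodge classes \cite{Sch}.

\section{Singular members of the linear system}\label{sec:strata}
We bound the dimension of a family of singular surfaces by the geometric genus of their resolutions.

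Note first that $A$ is globally generated. Indeed $H^j(A-jH)=0$ for $j>0$ by Kodaira vanishing, so $A$ is $0$-regular with respect to $H$.

By Noetherian induction choose a Whitney stratification of $|L|$ with the following properties. The smooth members form one stratum. The sheaf $R^2\pi_*\RR$ is locally constant on each stratum $Z$. After a finite \'etale cover of $Z$ its members are $T=\sum_{j=1}^c m_jT_j$, with $T_j$ distinct and integral and $m_j$ constant, and the $T_j$ have simultaneous resolutions $f_j:\widetilde T_j\to T_j\subset Y$. Put
\[
 p_Z=\sum_jh^{2,0}(\widetilde T_j).
\]

\begin{proposition}\label{prop:dim}
Every stratum $Z$ of singular members satisfies $\dim Z<e+p_Z$.
\end{proposition}

\begin{proof}
A tangent vector to $Z$ at $T$ deforms each $f_j$. Locally this deformation is a section $w$ of $f_j^*T_Y$, defined modulo vector fields on $\widetilde T_j$. The product $w\wedge df_j\wedge df_j$ is a global section of $\omega_{\widetilde T_j}\otimes f_j^*A$. If all these sections vanish, then $T$ does not move at its generic points and the tangent vector is zero. Thus we have an injection
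\begin{equation}\label{eq:tangent}
 T_{[T]}Z\hookrightarrow\bigoplus_jH^0(\widetilde T_j,\omega_{\widetilde T_j}\otimes f_j^*A).
\end{equation}
Put $t_{jl}=A\cdot T_j\cdot T_l$, and let $g_j$ be the genus of a general member of $|f_j^*A|$. Kawamata--Viehweg vanishing and Riemann--Roch give
\[
 h^0(\omega_{\widetilde T_j}\otimes f_j^*A)=h^{2,0}(\widetilde T_j)+g_j-h^{1,0}(\widetilde T_j).
\]
Adjunction gives $0\le g_j\le1+t_{jj}/2$, and the second inequality is strict if $T_j$ is not normal. Hence
\begin{equation}\label{eq:first}
 \dim Z-p_Z\le c+\tfrac12\sum_jt_{jj},\qquad t_{jj}\ge-2 .
\end{equation}

\emph{Members that are not integral or not normal.} Let $R=\sum T_j$. It is connected, and $t_{jl}\ge2$ for distinct components that meet, since $A$ has degree at least two on every curve. Therefore
\[
 A\cdot R^2\ge\sum_jt_{jj}+4(c-1).
\]
Moreover $A\cdot T_j\cdot R\ge0$. For $c\ge2$ this follows from $t_{jj}\ge-2$, and for $c=1$ from ampleness of $T_1$. Thus
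\[
 A\cdot L^2-A\cdot R^2=\sum_j(m_j-1)\,A\cdot T_j\cdot(L+R)\ge0,
\]
with strict inequality if $T$ is not reduced. Together these give
\[
 e\ge c+\tfrac12\sum_jt_{jj}+(c-1).
\]
Comparison with \eqref{eq:first} proves the proposition unless $T$ is integral and normal.

\emph{Normal members.} It suffices to show that \eqref{eq:tangent} is not surjective. Let $x$ be a singular point of $T$, with local equation $s$. Call a holomorphic two-form on $T^{\rm reg}$ \emph{bounded} if its pointwise norm, for a metric on $Y$, is bounded near $x$. After trivializing $A$, the sections in the image of \eqref{eq:tangent} are bounded, because $w$ is.

The bounded germs form a submodule $\mathcal B\subset\omega_{T,x}$. A generator of $\omega_{T,x}$ has norm comparable to $|ds|^{-1}$. So $\mathcal B$ is a proper submodule, and it has finite colength since it contains the Jacobian ideal times $\omega_{T,x}$. Choose $\omega\notin\mathcal B$ with $\mathfrak m_x\omega\subset\mathcal B$. Its norm is $O(r^{-1})$, where $r$ is the distance to $x$. The volume of $T$ in a ball of radius $r$ is $O(r^4)$, so $\omega$ is square integrable. It therefore extends holomorphically to $\widetilde T$. Thus $f_*\omega_{\widetilde T}$ has an unbounded germ at $x$.

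Three general sections of $H$ define a finite map $T\to\PP^2$. Let $\psi:\widetilde T\to\PP^2$ be the composite and put $\mathcal G=\psi_*(\omega_{\widetilde T}\otimes f^*(A-2H))$. Grauert--Riemenschneider and Kawamata--Viehweg vanishing give $H^1(\mathcal G(1))=0$. If $A\ne2H$, then $(A-2H)\cdot H\cdot L>0$, so $H^2(\mathcal G)=0$ by duality. Then $\mathcal G(2)$ is $0$-regular and globally generated. If $A=2H$, the trace gives $\mathcal G=\omega_{\PP^2}\oplus\mathcal G'$ with $H^2(\mathcal G')=0$. Then $\mathcal G'(2)$ is globally generated, and the summand $\omega_{\PP^2}$ consists of bounded forms. In both cases the stalk of $\mathcal G(2)$ at the image of $x$ is generated by global sections and bounded germs. So some global section of $\omega_{\widetilde T}\otimes f^*A$ is unbounded at $x$.
\end{proof}

The general subspace $B$ has codimension $e$ and is transverse to all strata. From now on $Z$ denotes a stratum of the induced Whitney stratification of $B$. Proposition~\ref{prop:dim} becomes
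\begin{equation}\label{eq:key}
 \dim_\RR Z\le2p_Z-2\qquad(Z\subset D).
\end{equation}
By Bertini's theorem we may also assume that $\TT$ is smooth.

\section{The Hodge norm on a singular surface}\label{sec:hodge}
We show that the two-forms on the resolution of a singular member continue to nearby smooth members. This keeps the solutions of $\gamma^{0,2}=\sigma$ away from $D$.

For $b\in B$ write $T_b=\sum m_jT_j$. Give $H^2(T_b,\RR)$ the form $c^2=\sum m_j\int f_j^*c^2$. Let $V_b$ be the orthogonal complement of $H^2(Y,\RR)$. Every class on $T_b$ is represented by a closed form on a neighborhood of $T_b$ in $Y$. It thus extends to the nearby members, and the form is preserved. The spaces $V_b$ are the stalks of a constructible sheaf $V$, which on $B^\circ$ is the local system $\Gamma\otimes\RR$.

Let $P_b$ be the space of real classes in $\bigoplus_j(H^{2,0}\oplus H^{0,2})(\widetilde T_j)$, with the positive definite form $\|x\|^2=\sum m_j\int x_j^2$. On a stratum $Z$ these spaces form a smooth vector bundle $P$ of rank $2p_Z$. For $c\in V_b$ let $c_+\in P_b$ be the projection of $(f_j^*c)_j$. Call $c$ \emph{pure} if $(f_j^*c)_j=c_+$.

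Every element of $P_b$ comes from a pure class. To see this, let $\Sigma$ be the singular locus of $(T_b)_{\rm red}$ and let $E$ be its preimage in $\widetilde T=\coprod\widetilde T_j$. In the exact sequence
\[
 H^2(T_b,\RR)\to H^2(\widetilde T,\RR)\oplus H^2(\Sigma,\RR)\to H^2(E,\RR)
\]
an element of $P_b$ restricts to zero on the curve $E$. Any lift is orthogonal to $H^2(Y,\RR)$ by its type.

Pullback gives a surjection $\HH_b\to\bigoplus H^2(\widetilde T_j,\OO)$. For $\xi\in\HH_b$ let $\xi_+\in P_b$ be the real class whose $(0,2)$-part is this pullback. On a smooth member, $\gamma^{0,2}=\xi$ if and only if $\gamma_+=\xi_+$.

\begin{lemma}\label{lem:cont}
Let $c$ be a local section of $V$ and $\sigma$ a continuous section of $\HH$. The functions $b\mapsto\|c_+\|$ and $b\mapsto\sigma_+\cdot c_+$ are continuous on $B$. Moreover $\|\sigma_+\|\le C\sup|\sigma|$ for a fixed metric on $\HH$ and a constant $C$.
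\end{lemma}

\begin{proof}
Since $B^\circ$ is dense, it suffices to consider sequences $b_n\to b$ with $b_n\in B^\circ$. Let $\omega_n$ be holomorphic two-forms on $T_{b_n}$ of norm at most one. For a smooth $(0,2)$-form $\phi$ on $Y$ we have
\[
 \Bigl|\int_{T_{b_n}}\omega_n\wedge\phi\Bigr|^2\le\int_{T_{b_n}}\phi\wedge\bar\phi\ \longrightarrow\ \sum_jm_j\int_{T_j}\phi\wedge\bar\phi .
\]
After passing to a subsequence, the functionals $\phi\mapsto\int\omega_n\wedge\phi$ converge. By the Riesz theorem the limit is $\sum m_j\int_{T_j}\omega^{(j)}\wedge\phi$, for square integrable $(2,0)$-forms with $\sum m_j\|\omega^{(j)}\|^2\le1$. The limit annihilates $\bar\partial$-exact forms. So each $\omega^{(j)}$ is holomorphic on the smooth part of $T_j$ away from $\Sigma$, and it extends to $\widetilde T_j$. Taking for $\phi$ the $(0,2)$-part of a representative of $c$ gives
\begin{equation}\label{eq:usc}
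 \limsup\|c_+\|_{b_n}\le\|c_+\|_b .
\end{equation}

Choose $c'$ pure at $b$ with $c'_+=c_+$ there. On a smooth member the form on $V$ is negative definite on $P^\perp$. Hence $\|c'_+\|^2_{b_n}\ge c'^2=\|c'_+\|_b^2$. With \eqref{eq:usc} this gives $\|c'_+\|_{b_n}\to\|c_+\|_b$. Applied to $c-c'$, \eqref{eq:usc} gives $\|(c-c')_+\|_{b_n}\to0$. This proves the first continuity statement.

Now take $\omega_n=c^{2,0}$ on $T_{b_n}$. By polarization, any limit $(\omega^{(j)})$ has the same pairings with $V_b$ as the $(2,0)$-part of $c_+$, so the two are equal. For a noncompact connected neighborhood $U$ of $T_b$ we have $H^3(U,\OO(-T_b))=0$. Hence $\HH$ has a frame near $b$ represented by $\bar\partial$-closed $(0,2)$-forms on $U$. Taking these for $\phi$ proves the other two assertions.
\end{proof}

For $c\in V_b$ put $\|c_-\|^2=\|c_+\|^2-c^2$. By Lemma~\ref{lem:cont} this is a continuous family of nonnegative quadratic forms, and it vanishes on pure classes. On a smooth member, $\|c\|^2=\|c_+\|^2+\|c_-\|^2$ is the Hodge norm.

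\begin{definition}\label{def:generic}
A $C^\infty$ section $\sigma$ of $\HH$ is \emph{generic} if the following hold.
\begin{enumerate}[label=(G\arabic*)]
\item For $b\in D$ there is no $\alpha\in H_2(T_b,\QQ)$ with $\alpha(c)=\sigma_+\cdot c_+$ for all pure $c\in V_b$.
\item On $B^\circ$ it is transverse to $\gamma^{0,2}$ for each local section $\gamma$ of $\Gamma^*$.
\end{enumerate}
\end{definition}

Generic sections are dense. Indeed, on a stratum $Z\subset D$ choose a smooth lifting of $P$ to pure classes. Each locally constant $\alpha$ then defines a local section of $P^*\simeq P$. Condition (G1) holds if $\sigma_+$ avoids these countably many sections. By \eqref{eq:key} the rank of $P$ exceeds $\dim_\RR Z$, so Sard's theorem applies. It applies to (G2) as well.

\begin{lemma}\label{lem:gap}
Let $\sigma$ be generic and fix $m_0$. There are $\epsilon\in(0,1)$ and a neighborhood $W$ of $D$ such that
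\[
 \|\gamma_+-\sigma_+\|>\epsilon(1+\|\gamma\|)
\]
on $W\cap B^\circ$, for all $\gamma\in\Gamma^*$ with $|\gamma^2|\le2m_0$. In particular each $\NL_{\mu,m}$ is a finite count.
\end{lemma}

\begin{proof}
Otherwise there are $b_n\to b\in D$, $\epsilon_n\to0$ and classes $\gamma_n$ violating the inequality. Since $\|\gamma_n\|^2=2\|\gamma_{n,+}\|^2-\gamma_n^2$ and $\|\sigma_+\|$ is bounded, $\|\gamma_n\|$ is bounded. So $\|\gamma_{n,+}-\sigma_+\|\to0$.

The functionals $c\mapsto\gamma_n\cdot c$ on $H^2(T_b,\RR)$ are rational with bounded denominators. They vanish on $H^2(Y,\RR)$, and are bounded on $V_b$ by Lemma~\ref{lem:cont}. Along a subsequence they therefore equal a fixed $\alpha\in H_2(T_b,\QQ)$. If $c$ is pure at $b$, then $\|c_-\|_{b_n}\to0$, and so
\[
 \alpha(c)=\lim\gamma_{n,+}\cdot c_+=\sigma_+(b)\cdot c_+ .
\]
This contradicts (G1).

The solutions of $\gamma_+=\sigma_+$ with $|\gamma^2|\le2m_0$ thus lie over a compact subset of $B^\circ$ and have bounded Hodge norm. They are isolated by (G2), hence finite in number.
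\end{proof}

\section{A theta form with compact support}\label{sec:theta}
The Kudla--Millson form is modular for every smooth family of maximal positive subspaces of $V$, whether or not it comes from Hodge theory. We use this freedom near the discriminant.

\subsection{Positive subspaces adapted to the strata}
Choose control data for the Whitney stratification \cite{Mather}. These include tubular neighborhoods $U_Z$ of the strata and smooth retractions $\pi_Z:U_Z\to Z$. Two tubes meet only if one stratum $Z'$ lies in the closure of the other stratum $Z$. In that case $\pi_{Z'}\pi_Z=\pi_{Z'}$ wherever both sides are defined. We shrink the tubes freely. Classes on $T_{\pi_Z(b)}$ extend to $T_b$, so a subbundle $Q_Z\subset V|_Z$ gives a field of subspaces $\pi_Z^*Q_Z\subset V$ on $U_Z$.

\begin{proposition}\label{prop:control}
Fix $\epsilon\in(0,1)$, a neighborhood $W$ of $D$ and a smooth section $\sigma$ of $\HH$. On each stratum $Z$, including $B^\circ$, there are a smooth subbundle $Q_Z\subset V|_Z$ and a smooth linear form $\lambda_Z$ on it, with the following properties.
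\begin{enumerate}[label=(\alph*)]
\item The map $c\mapsto c_+$ is an isomorphism $Q_Z\to P|_Z$. For $0\ne c\in Q_Z$,
\[
 \|c_-\|<\epsilon\|c_+\|,\qquad|\lambda_Z(c)-\sigma_+\cdot c_+|<\epsilon\|c_+\| .
\]
\item If $Z'$ lies in the closure of $Z$, then on $Z\cap U_{Z'}$ the bundle $Q_Z$ contains $\pi_{Z'}^*Q_{Z'}$, and $\lambda_Z$ restricts to $\pi_{Z'}^*\lambda_{Z'}$.
\item On $B^\circ\setminus W$ one has $Q_{B^\circ}=P$ and $\lambda_{B^\circ}(c)=\sigma_+\cdot c$.
\end{enumerate}
The same bundles $Q_Z$ can be used for two given sections $\sigma$.
\end{proposition}

\begin{proof}
We use induction on $\dim Z$, and take the tubes of the strata of $D$ inside $W$. Describe $Q_Z$ by the linear section $P\to V|_Z$ inverse to $c\mapsto c_+$, and regard $\lambda_Z$ as a form on $P$. In these terms (a) is a convex condition, and (b) and (c) are affine conditions. By a partition of unity it suffices to find local solutions.

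Let $b\in Z$. The lower strata whose tubes contain $b$ are totally ordered. By induction and the relation $\pi_{Z''}\pi_{Z'}=\pi_{Z''}$, the subspaces they define near $b$ are nested, with compatible linear forms. Let $(Q',\lambda')$ be the largest, or zero if there is none. By Lemma~\ref{lem:cont} the strict inequalities in (a) persist near each lower stratum. After shrinking the tubes, they therefore hold on $Q'$. In particular $Q'\to P$ is injective.

Lift the orthogonal complement of its image smoothly to pure classes, and let $Q_Z$ be the sum of this lift and $Q'$. Put $\lambda_Z=\lambda'$ on $Q'$ and $\lambda_Z(c)=\sigma_+\cdot c_+$ on the lift. For $c=c'+c''$ in this decomposition, $\|c_-\|=\|c'_-\|$ and $\|c_+\|\ge\|c'_+\|$. This proves (a).

After patching, (b) holds on smaller tubes. On $B^\circ$, outside the tubes, the local solution is the one in (c). A second section $\sigma$ is carried along in the same construction.
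\end{proof}

Write $Q=Q_{B^\circ}$ and $\lambda=\lambda_{B^\circ}$. By (a), $Q$ is a family of maximal positive subspaces of $V|_{B^\circ}$. Orient it by $Q\simeq P\simeq\HH$. Give it the orthogonal projection $\nabla$ of the flat connection.

Let $\mathsf U$ be the Mathai--Quillen Thom form of $(Q,\nabla)$, with Gaussian $e^{-\pi|s|^2}$ \cite{MQ}. It is closed of degree $2p$. In a local orthonormal frame $u_1,\dots,u_{2p}$, its pullback by a section $s=\sum s_au_a$ has the following shape. It is $e^{-\pi|s|^2}$ times a linear combination of products of one-forms $(\nabla s)_a$ and curvature entries $R_{aa'}$. In each product every index $1,\dots,2p$ occurs exactly once.

For a local section $\gamma$ of $\Gamma^*$ and $r\in[0,1]$, let $s_{\gamma,r}$ be the section of $Q$ dual to the linear form $c\mapsto\gamma\cdot c-r\lambda(c)$.

\begin{lemma}\label{lem:vanish}
Let $\theta\mapsto(y(\theta),r(\theta))$, $\theta\in[0,1]$, be a smooth path with $y>0$. The form $(\sqrt{2y}\,s_{\gamma,r})^*\mathsf U$ on $B^\circ\times[0,1]$ vanishes over $U_Z\cap B^\circ$, for every stratum $Z\subset D$ and every $\gamma$.
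\end{lemma}

\begin{proof}
By (b) we can choose the frame so that the vectors $u_a$ with $a\le2p_Z$ are pulled back from an orthonormal frame of $Q_Z$. Let $\mathcal I$ be the ideal of forms generated by $\pi_Z^*\Omega_Z^1$ and $d\theta$.

Let $a\le2p_Z$. The flat derivative $du_a$ has coefficients in $\mathcal I$. The component $\sqrt{2y}\,(\gamma\cdot u_a-r\lambda(u_a))$ of our section $s$ is a function of $\pi_Z(b)$ and $\theta$. The connection forms are $du_a\cdot u_{a'}$ up to sign. Hence $(\nabla s)_a\in\mathcal I$. By the Gauss equation $R_{aa'}=\pm(du_a)^\perp\cdot(du_{a'})^\perp$, where $\perp$ is the projection to $Q^\perp$. So $R_{aa'}\in\mathcal I$, and $R_{aa'}\in\mathcal I^2$ if also $a'\le2p_Z$.

Every product in $s^*\mathsf U$ therefore lies in $\mathcal I^{2p_Z}$. The ideal $\mathcal I$ is generated by $\dim_\RR Z+1$ one-forms. By \eqref{eq:key} its power $\mathcal I^{2p_Z}$ is zero.
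\end{proof}

\subsection{Modularity of the series}
We use the following theorem of Kudla and Millson \cite{KM}, in the form given by Branchereau \cite{Br}. For $\tau=x+iy$, the differential forms
\[
 \Theta_\mu(\tau)=\sum_{\gamma\in\mu+\Gamma}q^{-\gamma^2/2}\,(\sqrt{2y}\,s_{\gamma,0})^*\mathsf U
\]
converge absolutely, locally uniformly with all derivatives. At each point of $B^\circ$ they transform with weight $\frac12\rk\Gamma$ under the Weil representation of $\Gamma(-1)$. This is the pullback, by the map defining $Q$, of the corresponding statement on the symmetric space of $\Gamma\otimes\RR$.

\begin{proof}[Proof of Theorem~\ref{thm:NL}]
Fix a generic $\sigma$ and $m_0$. Take $\epsilon$ and $W$ from Lemma~\ref{lem:gap}, and $(Q,\lambda)$ from Proposition~\ref{prop:control}. Put
\[
 I_{\mu,m}=\int_{B^\circ}\ \sum_{\gamma\in\mu+\Gamma,\ \gamma^2=-2m}(\sqrt{2y}\,s_{\gamma,r})^*\mathsf U .
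\]
By Lemma~\ref{lem:vanish} the integrand has support in a fixed compact subset of $B^\circ$, and so do the homotopies in $y$ and $r$. On this compact set the sum has Gaussian convergence. By Stokes' theorem, $I_{\mu,m}$ is independent of $y$ and $r$.

Take $r=0$. Then
\[
 \int_{B^\circ}\Theta_\mu(\tau)=\sum_mI_{\mu,m}q^m ,
\]
so this series is holomorphic and has the required transformation law. If $m<0$, then $|s_{\gamma,0}|^2\ge\gamma^2>0$, and letting $y\to\infty$ gives $I_{\mu,m}=0$. Thus the series is a holomorphic modular form.

Now take $r=1$ and $|m|\le m_0$. For $c\in Q$ with $\|c_+\|=1$, property (a) gives
\[
 \bigl|\gamma\cdot c-\lambda(c)-(\gamma_+-\sigma_+)\cdot c_+\bigr|\le\epsilon(1+\|\gamma\|).
\]
By Lemma~\ref{lem:gap}, neither $s_{\gamma,1}$ nor $\gamma_+-\sigma_+$ has a zero in $W$. Outside $W$ the two sections agree, by (c). As $y\to\infty$ the integral tends to the signed number of these transverse zeros. Hence $I_{\mu,m}=\NL_{\mu,m}$ for $|m|\le m_0$.

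The same $Q$ serves for two generic sections, so the count does not depend on $\sigma$. For each $m_0$ we have found a modular form agreeing with $(\NN_\mu)$ through order $m_0$. The space of these modular forms has finite dimension, so they are all equal for large $m_0$.
\end{proof}

\section{Twisted sheaves and their virtual class}\label{sec:twist}
We realize the perturbation $\sigma$ on the moduli space of sheaves. From now on $v$ is as in Theorem~\ref{thm:main}, and $M_B=M(v)\times_{|L|}B$.

\subsection{The twisted moduli space}
A flat family of pure surface sheaves on $Y$ is annihilated by the equation of its divisor. Indeed, away from a subset that is finite over the base it has a resolution of length one, whose determinant is that equation. By purity it has no sections supported on that subset. So $M_B$ parametrizes sheaves on the surfaces $T_b$.

Represent $\xi\in H^2(T_b,\OO)$ by a \v Cech cocycle $\xi_{jkl}$. A \emph{$\xi$-twisted sheaf} consists of coherent analytic sheaves on the sets of the cover, with transition isomorphisms satisfying
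\[
 g_{jk}g_{kl}g_{lj}=\exp(2\pi i\,\xi_{jkl}).
\]
Since $H^1(T_b,\OO)=0$, the isomorphism classes do not depend on the cocycle. Purity and the divisor $\dv F$ are local notions and are defined as before. Writing $\xi_{jkl}$ as the coboundary of a continuous cochain defines a Chern character in $H^*(Y,\QQ)$, which is locally constant in families. By the exponential sequence, with the appropriate sign convention, the $\xi$-twisted line bundles on a smooth member correspond to the classes $\gamma\in H^2(T_b,\ZZ)$ with $\gamma^{0,2}=\xi$.

We use the following standard results of analytic deformation theory. Coherent sheaves with compact support have semiuniversal deformations \cite{ST}, versality is open \cite{Fl}, and simple sheaves form a possibly non-Hausdorff complex space \cite{KO}. These constructions describe a sheaf by data on a finite Stein cover. The twist only multiplies the cocycle equation by a unit depending holomorphically on $(b,\xi)$, so they apply to twisted sheaves. So does the obstruction theory of \cite{HT}, since $R\mathcal Hom(F,F)$ is untwisted. Virtual classes \cite{BF} of complex spaces are taken in Borel--Moore homology, as in \cite{KL}.

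Let $\MM^s\to\HH$ be the space of triples $(b,\xi,F)$, where $F$ is a simple pure $\xi$-twisted sheaf on $T_b$ with $\dv F=T_b$ and Chern character $v$.

\begin{proposition}\label{prop:proper}
There are a neighborhood $\HH^\circ$ of the zero section, with convex fibers, and an open Hausdorff subset $\MM\subset\MM^s$ which is proper over $\HH^\circ$ and restricts to $M_B$ on the zero section.
\end{proposition}

\begin{proof}
The compact space $M_B$ is open in the restriction of $\MM^s$ to the zero section. For $F,F'\in M_B$ every nonzero map $F\to F'$ is an isomorphism. The same holds for nearby twisted sheaves with equal $(b,\xi)$. If $F\not\simeq F'$, then $\Hom$ vanishes nearby by semicontinuity. If $F=F'$, a nonzero map nearby is close to a multiple of the identity.

Two points of $\MM^s$ that cannot be separated admit a nonzero map between them, again by semicontinuity. So $M_B$ has a Hausdorff neighborhood. Since $M_B$ is compact and this neighborhood is locally compact, it can be shrunk to be proper over a neighborhood of the zero section.
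\end{proof}

\subsection{The virtual class}
\begin{proposition}\label{prop:vir}
There is a class $[\MM]^{\vir}\in H^{\rm BM}_{2p}(\MM)$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For every smooth section $\sigma$ with values in $\HH^\circ$, the intersection number of $[\MM]^{\vir}$ with $\sigma$ is $\Omega(v)$.
\item Over $B^\circ$, the space $\MM$ is locally the relative Hilbert scheme $\Hilb^n(\TT/B)$, mapping to the graph of a section $\gamma^{0,2}$. The virtual class pushes forward to $a_n$ times this graph, where
\[
 \sum_{n\ge0}a_nq^n=\prod_{j\ge1}(1-q^j)^{-\delta}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
To obtain an obstruction theory we extend the twist from $T_b$ to its formal neighborhood in $Y$. Let $B'\to B$ be an affine bundle whose total space is an affine variety. A prime denotes pullback to $B'$. Let $\TT'_l$ be the $l$th infinitesimal neighborhood of $\TT'$ in $Y\times B'$. The fibers are surfaces and $B'$ is affine, so the maps
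\[
 H^2(\TT'_{l+1},\OO)\to H^2(\TT'_l,\OO)
\]
are surjective. The module $H^0(B',\HH')$ is projective. We can therefore lift the classes $\xi$, linearly and compatibly in $l$, to \v Cech cocycles on all $\TT'_l$. Over $\HH'$ this gives a twist on the formal completion of $Y$ along $T_b$. We compute $\Ext$ groups on this completion.

Let $F\in\MM^s$. A general section of $A$ gives an injection $F\otimes K_Y\to F$ which is not surjective. Since $F$ is simple, $\Hom(F,F\otimes K_Y)=0$, and $\Ext^3(F,F)=0$ by duality. The deformations of $F$ on the formal threefold are thus governed by the two-term complex $(\tau^{\ge1}\RHom(F,F))[1]$, of rank $e$. Imposing $\dv F=T_b$ gives a perfect obstruction theory for $\MM'\to\HH'$, with tangent complex
\begin{equation}\label{eq:pot}
 \fib\Bigl((\tau^{\ge1}\RHom(F,F))[1]\xrightarrow{\ d(\dv)\ }H^0(T_b,L|_{T_b})\Bigr).
\end{equation}
Its rank is $e-\dim|L|=-p$. The resulting virtual class descends to a class $[\MM]^{\vir}\in H^{\rm BM}_{2p}(\MM)$, because $\MM'\to\MM$ is an affine bundle.

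At $\xi=0$ the twist is trivial on the whole formal neighborhood. There \eqref{eq:pot} is the obstruction theory of $M(v)\times_{|L|}B'$. By base change, the intersection of $[\MM]^{\vir}$ with the zero section is $\dv^*h^e\cap[M(v)]^{\vir}$. The map $\MM\to\HH^\circ$ is proper, and $\sigma$ is homotopic to zero in $\HH^\circ$. This proves (i).

Over $B^\circ$ a sheaf in $\MM$ is $\ell\otimes I_Z$, with $\ell$ a twisted line bundle, and the same holds in families. The class $\gamma$ of $\ell$ determines both $\ell$ and $\xi=\gamma^{0,2}$. This gives the local description in (ii). In particular $\MM$ is smooth there, of dimension $p+2n$. Its virtual class is the Euler class of an obstruction bundle of rank $2n$.

Put $N=L|_T$. In the $K$-theory of a fiber $\Hilb^n(T)$ we have
\[
 \RHom_Y(F,F)=\RHom_T(I_Z,I_Z)-\RHom_T(I_Z,I_Z\otimes N).
\]
Modulo trivial bundles, $-\RHom_T(I_Z,I_Z)$ is the tangent bundle. So the obstruction bundle has the Chern classes of $-\RHom_T(I_Z,I_Z\otimes N)$. By Carlsson and Okounkov \cite{CO}, the generating series of the top Chern numbers of this class is $\prod_j(1-q^j)^{-c_2(T_T\otimes N)}$. The normal sequence of $T$ gives $c_2(T_T\otimes N)=\delta$.
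\end{proof}

The next lemma removes all sheaves on singular members, including those of higher rank on multiple components.

\begin{lemma}\label{lem:none}
If $\sigma$ is generic and $b\in D$, there is no $\sigma(b)$-twisted sheaf $F$ with $\dv F=T_b$.
\end{lemma}

\begin{proof}
Suppose that $F$ exists. The pullback $f_j^*F$ has positive rank $r_j$. Its determinant is a line bundle on $\widetilde T_j$ twisted by $r_jf_j^*\sigma(b)$. Hence $f_j^*\sigma(b)=\gamma_j^{0,2}$ for some $\gamma_j\in H^2(\widetilde T_j,\QQ)$. The homology class $\alpha=\sum m_jf_{j*}\gamma_j$ satisfies $\alpha(c)=\sigma_+\cdot c_+$ for all pure $c$. This contradicts (G1).
\end{proof}

\section{Stable limits of twisted line bundles}\label{sec:limits}
It remains to show that each solution counted by $\NL_{\mu,m}$ occurs in $\MM$, even if it lies very close to the discriminant.

Fix $K\ge0$. Let $\cS\to B^\circ$ be the covering space of classes $\gamma\in\Gamma^*$ with $|\gamma^2|\le K$. It maps to $\HH$ by $\gamma\mapsto\gamma^{0,2}$. We use the main theorem of Schnell \cite{Sch}, which builds on work of Cattani, Deligne and Kaplan:

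\smallskip
\emph{The space $\cS$ is a dense open subset of a normal complex space $\overline\cS$, and $\cS\to\HH$ extends to a finite holomorphic map $\overline\cS\to\HH$.}
\smallskip

Schnell's target is the linear space dual to the lowest Hodge piece of the intermediate extension of the variation of Hodge structure. Since $\TT$ is smooth, this piece is $\pi_*\omega_{\TT/B}=\HH^*$ by Saito \cite{Sa}. Thus $\NL_{\mu,m}$ is the intersection number of the corresponding part of $\overline\cS$ with the zero section.

\begin{proposition}\label{prop:capture}
After shrinking $\HH^\circ$, the space $\MM$ contains every twisted sheaf $\ell\otimes I_Z$ of character $v$ on a smooth member whose twist lies in $\HH^\circ$.
\end{proposition}

\begin{proof}
For small $\HH^\circ$, Lemma~\ref{lem:cont} and the inequality $\gamma_0^2\le\|\gamma_+\|^2$ force $\gamma_0^2\le0$. By \eqref{eq:Delta} only finitely many pairs $(\gamma_0^2,n)$ occur, and we fix one.

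The sheaves in question form a relative Hilbert scheme over an open subset of $\cS$, with connected fibers. By Proposition~\ref{prop:proper}, those lying in $\MM$ form an open and closed subset. So the omitted sheaves lie over a union of connected components. As $\overline\cS$ is normal, the closure of this union is open and closed in the part of $\overline\cS$ over $\HH^\circ$. It is finite over $\HH^\circ$. It therefore suffices to show that it has no point over the zero section.

Suppose it has one. Choose a disc $\DD\to\overline\cS$ centered at this point, whose punctured disc $\DD^*$ lies in $\cS$. We allow finite base changes of $\DD$. We obtain a family $\TT_\DD$, a holomorphic twist $\xi(t)$ with $\xi(0)=0$, and a monodromy invariant integral class $\gamma$ with $\gamma^{0,2}=\xi$. This class defines a twisted line bundle $\ell$ over $\DD^*$.

\emph{A coherent extension.} Let $\widetilde\TT\to\TT_\DD$ be a projective semistable model. By the local invariant cycle theorem, some multiple $N\gamma$ is the restriction of an integral class on $\widetilde\TT$. The image of this class in the second direct image of $\OO_{\widetilde\TT}$ equals $N\xi$ on $\DD^*$. That direct image is locally free, so the equality holds on $\DD$. Hence $\ell^N$ extends to a twisted line bundle on $\widetilde\TT$.

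Consider the sections of $\ell$ whose $N$th powers are holomorphic in this extension. Locally $\ell$ is an $N$th root of the trivial bundle on the complement of a normal crossing divisor. So these sections are generated by a monomial with fractional exponents, and they form a coherent extension of $\ell$.

Push this extension forward to $\TT_\DD$ and take its double dual. The result is flat over $\DD$ and has a pure special fiber. Choose $n$ generically distinct sections of $\TT_\DD\to\DD$. For each in turn, take the kernel of the map onto the restriction to that section modulo torsion. These quotients are flat, so the special fiber remains pure. We obtain a flat twisted family $\mathcal F$ whose general fiber is one of the omitted sheaves. Its special fiber is an untwisted pure sheaf of character $v$.

\emph{A stable extension.} Apply Langton's algorithm, replacing $\mathcal F$ by the kernel of its map to the quotient of $\mathcal F_0$ by the maximal destabilizing subsheaf. This uses stability only on the untwisted special fiber. If the algorithm did not stop, the proof of \cite[Theorem~2.B.1]{HL} would give compatible flat quotients of $\mathcal F/t^l\mathcal F$ for all $l$, for one of the modified families $\mathcal F$. Their special fiber would be a destabilizing quotient, whose divisor is a nonzero proper part of $T_0$. Taking divisors would factor the equation of $\TT_\DD$ over $\CC[[t]]$. This is impossible, since the general fiber is smooth and connected.

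So we may assume that $\mathcal F_0$ is semistable. It is then stable and belongs to $M_B$. The nearby fibers lie in the open set $\MM$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a generic $\sigma$ with values in $\HH^\circ$. By Proposition~\ref{prop:vir}(i), $\Omega(v)$ is the intersection number of $[\MM]^{\vir}$ with $\sigma$. By Lemma~\ref{lem:none} this intersection is supported over $B^\circ$. By Propositions~\ref{prop:capture} and~\ref{prop:vir}(ii), each solution of $\gamma^{0,2}=\sigma$ with $\gamma_0\in\mu(v)+\Gamma$ contributes its sign times $a_n$, where $n$ is given by \eqref{eq:Delta}. Therefore
\[
 \Omega(v)=\sum_{m+n=\Delta(v)}\NL_{\mu(v),m}\,a_n .
\]
This is the stated coefficient. Finally $\rk\Gamma=\chi_{\rm top}(T)-2-b_2(Y)$ and $\chi_{\rm top}(T)=\delta-A\cdot L^2$. So the weight is $\frac12(\rk\Gamma-\delta)=-e-\frac12b_2(Y)$.
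\end{proof}

\begin{corollary}\label{cor:growth}
The constant term of $\NN_\mu$ is $(-1)^p$ for $\mu=0$ and zero otherwise. For fixed $L$ and $v$ as in Theorem~\ref{thm:main}, one has $\Omega(v)>0$ when $\Delta(v)$ is large, and
\[
 \log\Omega(v)\sim2\pi\sqrt{\frac{(L^3+c_2(Y)\cdot L)\,\Delta(v)}{6}}\qquad(\Delta(v)\to\infty).
\]
\end{corollary}

\begin{proof}
The class $\gamma=0$ contributes $\int_Bc_p(\HH)=(-1)^p$, by \eqref{eq:H}. Suppose that a component of $\overline\cS$ with $\gamma^2=0$ meets the zero section, and choose a disc as in the last proposition. The class $\gamma\in\Gamma^*$ is monodromy invariant, so it lies in the part $W_2$ of the limit mixed Hodge structure. Relative two-forms on the semistable model give sections of $\HH^*$, and $\xi(0)=0$. Hence $\gamma$ lies in $F^1$. Its image in $\mathrm{Gr}^W_2$ is a primitive real $(1,1)$-class of square zero, so this image vanishes. Then $\gamma\in W_1\cap F^1\cap\overline{F^1}=0$. This proves the first assertion.

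The most polar term of $(\NN_\mu/\eta^\delta)$ is therefore $(-1)^pq^{-\delta/24}$, in the component $\mu=0$. The transformation law of Theorem~\ref{thm:NL} carries it to every component with the positive coefficient $|\Gamma^*/\Gamma|^{-1/2}$. The circle method then gives a leading term which is a positive constant times a power of $\Delta(v)$ times $\exp(4\pi\sqrt{\delta\Delta(v)/24})$.
\end{proof}

\begin{remark}
For quartics in $\PP^3$ one has $\delta=88$ and $\NN_0=-1+108q+\cdots$ by \cite{MP}. The number $108$ comes entirely from the vanishing cycles of the nodal members of a pencil. Thus
\[
 \NN_0/\eta^{88}=q^{-88/24}(-1+20q+\cdots).
\]
As a check, consider the sheaves $I_{x/T}$, parametrized by the incidence variety $\{x\in T\}$. Their virtual tangent class is the tangent bundle of this variety minus $\Lambda^2T_{\PP^3}$. The resulting degree is $c_3(\Lambda^2T_{\PP^3})=20$, in agreement with the second coefficient.
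\end{remark}

\end{document}
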